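\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,stmaryrd,mathrsfs}
\usepackage[colorlinks=true,citecolor=black,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\Ha}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\be}{\mathbf e}
\newcommand{\sH}{\mathsf H}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sing}{\mathrm{Sing}}
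\newcommand{\LO}{\mathrm{LO}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\pt}[1]{\llbracket #1\rrbracket}

\title[Singular and branch sets of stationary graphs]{Measure of the singular set and rectifiability of the branch set for stationary multivalued graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The branch set of an $m$-dimensional stationary $2$-valued Lipschitz graph is shown to be $(m-2)$-rectifiable. Around each branch point, the branch set and the singular set have finite Minkowski content of dimension $m-2$ and $m-1$ respectively. The proof applies to points of top density in any multiplicity for which an $\eps$-regularity theorem is available.
\end{abstract}

\maketitle
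\tableofcontents

\section{Introduction}

By Allard's theorem \cite{All}, a stationary integral varifold is smooth near every point of density one. The main difficulty in going further lies at the points where a tangent cone is a plane of higher multiplicity. For $2$-valued Lipschitz graphs of dimension $m$, Hirsch and Spolaor \cite{HS} proved that the singular set has Hausdorff dimension at most $m-1$. Here we pass from the dimension of this set to its measure, and we obtain rectifiability and a measure bound for the branch set in dimension $m-2$.

Throughout, $m\ge2$. If $f\colon\Omega\subset\R^m\to\A_Q(\R^n)$ is Lipschitz, $\bG_f$ is its graph, $\bar f$ is the average of its values and $\Delta(f):=\{f=Q\pt{\bar f}\}$ (see \cite{DS1,DS2}). We set $f_{x,r}(z):=r^{-1}(f(x+rz)\ominus\bar f(x))$. The least number of balls of radius $s$ needed to cover a set $S$ is denoted by $\cN(S,s)$.

\begin{definition}
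Let $f\colon\Omega\to\A_2(\R^n)$ be Lipschitz with stationary graph.
\begin{itemize}
\item $\Sing(f)$ is the set of points having no neighborhood in which $f$ is the sum of two analytic maps that are either identical or everywhere distinct.
\item The \emph{branch set} $\cB(f)$ consists of those $x\in\Sing(f)\cap\Delta(f)$ over which some tangent cone to $\bG_f$ is a plane with multiplicity $2$.
\item $\LO(f)$ is the set of those $x\in\Omega$ for which there are $x_j\to x$ and $r_j\to0$ such that $f_{x_j,r_j}\to2\pt u$ locally uniformly, with $u$ $1$-homogeneous and not linear. Such cones $u$ were found by Lawson and Osserman \cite{LO}.
\end{itemize}
\end{definition}

\begin{theorem}[Measure of the singular and branch sets]\label{thm:main}
Let $\Omega\subset\R^m$ be open and let $f\colon\Omega\to\A_2(\R^n)$ be Lipschitz with stationary graph. Then $\cB(f)$ is countably $(m-2)$-rectifiable. For every compact $E\subset\Omega\setminus\LO(f)$ there is $C<\infty$ such that
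\[
\cN(\Sing(f)\cap E,s)\le Cs^{1-m}\quad\text{and}\quad\cN(\cB(f)\cap E,s)\le Cs^{2-m}\qquad\forall s\in(0,1].
\]
In particular $\Ha^{m-1}(\Sing(f)\cap E)<\infty$ and $\Ha^{m-2}(\cB(f)\cap E)<\infty$.

The set $\LO(f)$ is relatively closed, contains no branch point and has dimension at most $m-3$. It is empty if $m\le3$, if $n=1$, or if $\Lip(f)\le\eps(m,n)$.
\end{theorem}

Both exponents are attained: the first by two planes crossing along an $(m-1)$-plane, the second by $\{w^2=z^3\}\times\R^{m-2}$.

The analysis near branch points does not use that the multiplicity is $2$. The next definition retains what we need of the framework of Krummel, Minter and Wickramasekera \cite[Section 1.1]{KMW}. Every class considered there satisfies it.

\begin{definition}\label{def:reg}
Let $\mathcal V$ be a class of stationary integral $m$-varifolds in $\bB_2\subset\R^{m+n}$, closed under rotations and under rescaling a smaller ball to $\bB_2$. We call $\mathcal V$ \emph{$\eps$-regular up to multiplicity $Q$} if there are $\eps,\alpha',C>0$ for which the following holds. Let $V\in\mathcal V$ satisfy $\|V\|(\bB_2)<(Q+\frac12)\omega_m2^m$ and $\hat E^2:=\int_{\bC_1}\dist^2(\cdot,\pi_0)\,d\|V\|<\eps^2$. Then:
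\begin{itemize}
\item[(a)] in $\bB_{15/8}\cap\bC_{1/2}$, $V$ is the graph of a $Q'$-valued map $f$, with $Q'\le Q$ and $\sup|f|+\Lip(f)\le C\hat E$;
\item[(b)] at each point $p$ of this graph the tangent cone $\mathbf T_p$ is unique, and it is a sum of planes or a sum of half-planes with a common boundary;
\item[(c)] if $p$ is singular with density $Q'$, then $\int_{\bB_r(p)}\dist^2(\cdot,p+\mathbf T_p)\,d\|V\|\le Cr^{m+2+2\alpha'}$ for $r<\frac14$.
\end{itemize}
\end{definition}

\begin{theorem}[Arbitrary multiplicity]\label{thm:Q}
Let $\mathcal V$ be $\eps$-regular up to multiplicity $Q$. Let $p$ be a singular point of $V\in\mathcal V$ at which a tangent cone is a plane with multiplicity $Q$. Let $S$ be the set of singular points of density at least $Q$, and $S^\flat\subset S$ the set of those with a planar tangent cone. Then there are $r,C>0$ such that $S^\flat\cap\bB_r(p)$ is countably $(m-2)$-rectifiable and
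\[
\cN(S\cap\bB_r(p),s)\le Cs^{1-m},\qquad\cN(S^\flat\cap\bB_r(p),s)\le Cs^{2-m}\qquad\forall s\in(0,1].
\]
\end{theorem}

The hypothesis holds for stationary $2$-valued $L$-Lipschitz graphs over any plane, for every $L$, by Becker-Kahn, Minter and Wickramasekera \cite{BKMW}. It holds for stable hypersurfaces without classical singularities of density less than $Q$, by Minter and Wickramasekera \cite{MW}. See \cite[Section 1.1]{KMW} for both statements. Luchese \cite{Luc} verified it for stationary $C^{1,\alpha}$ $Q$-valued graphs of small slope.

The closest earlier work is \cite{KMW}, where it is proved that $\dim\cB(f)\le m-2$ and, more generally, that the branch points of density $Q$ in Theorem \ref{thm:Q} form a set of dimension at most $m-2$. Combined with \cite{BK} or \cite{NV2}, this shows that $\Sing(f)$ is countably $(m-1)$-rectifiable. It does not give rectifiability of the branch set, nor finite measure of either set near a branch point. A recent preprint \cite{OAI} extends the dimension bound of \cite{HS} to all stationary integral varifolds. That statement also concerns the Hausdorff dimension only, and we do not use it.

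For $2$-valued graphs of class $C^{1,\alpha}$, Simon and Wickramasekera \cite{SW} bounded the dimension of the branch set, and Krummel and Wickramasekera \cite{KW} decomposed it locally into finitely many locally rectifiable pieces. Stationary Lipschitz graphs need not be $C^1$ near a branch point when $n\geq2$, because four half-planes can balance without forming two planes. Under minimizing assumptions, we mention the rectifiability theorems of De Lellis, Marchese, Spadaro and Valtorta \cite{DMSV} for the Dirichlet energy and of Skorobogatova \cite{Sko} for hypersurfaces mod $2Q$.

When $m=2$, it is shown in \cite{KMW} that the branch points of density $Q$ form a union of two discrete sets. In the remark following their Theorem A, the authors conjecture that one of the two cannot accumulate on the other. Our results confirm this.

\begin{corollary}[Two-dimensional case]
If $m=2$, the point $p$ in Theorem \ref{thm:Q} is isolated in $S^\flat$. A stationary $2$-valued Lipschitz graph over a planar domain has locally finitely many branch points, and its singular set has locally finite length.
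\end{corollary}

\subsection{Strategy and new ingredients}
We use no center manifold. As in \cite{SW}, we work with the frequency of $w=f\ominus\bar f$, which is one and the same function for all base points. Since $\bar f$ is only Lipschitz, we replace it in each ball by a solution of the minimal surface system with the same boundary values. Classical minimal graphs are used scale by scale in a related way in \cite{BDF}.

The first step is to exclude that $w$ vanishes to infinite order. A given comparison graph is accurate only as long as $-\log\int_{B_r}|w|^2$ grows by at most a fixed factor. We prove a three-ball inequality with almost optimal constant on such ranges of scales, however short they are, and deduce that their lengths must increase. This gives a scale at which the frequency is bounded, simultaneously for all nearby centers.

The frequency is then almost monotone at all flat points. At a non-flat point $y$ it is almost monotone down to a radius $\rho_y$, below which the singular set lies in a bounded number of Lipschitz graphs. A single packing estimate, in the spirit of Naber--Valtorta \cite{NV1} and of \cite{DMSV}, gives both measure bounds. As in \cite{HS}, the energy of a blow-up sequence need not converge strongly. Our limits are a reduced form of the measure solutions introduced there. By treating the frequency as an additional coordinate, we avoid the estimate on its spatial oscillation needed in \cite{DMSV}.

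\subsection{On the hypotheses}
\begin{remark}[The set $\LO(f)$]
Near $\LO(f)$ the two sheets collapse onto a singular cone, and there is no smooth comparison graph. We do not know whether the measure bounds hold across this set. The rectifiability statement is not affected by it.
\end{remark}

\begin{remark}[External results]
Theorem \ref{thm:main} relies on the $\eps$-regularity theorem of \cite{BKMW}, in the form of Definition \ref{def:reg}. The other non-classical results that we quote are stated in Appendix \ref{app}.
\end{remark}

\subsection{Plan of the paper}
Section \ref{s:comp} constructs the comparison graphs and Section \ref{s:uc} proves unique continuation. Section \ref{s:freq} studies the frequency at collapsed points and its blow-ups. Section \ref{s:cov} contains the covering argument. The two theorems are proved in Section \ref{s:end}.

\subsection{Notation}
We write $B_r$ and $\bB_r$ for open balls in $\R^m$ and $\R^{m+n}$, $\pi_0=\R^m\times\{0\}$ and $\bC_r=B_r\times\R^n$. Repeated coordinate indices are summed. The average-free part of $f$ is $\mathring f:=f\ominus\bar f$, which we call $w$ when $f$ is fixed. For $P\in\R^{n\times m}$ we put
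\[
F(P):=\sqrt{\det(\Id+P^TP)},\qquad a(P):=F(P)(\Id+P^TP)^{-1},\qquad h(P):=(\Id+PP^T)^{-1}.
\]

\section{Comparison with single-valued minimal graphs}\label{s:comp}

A \emph{model cone} is a $1$-homogeneous Lipschitz map $\R^m\to\A_Q(\R^n)$ whose graph is stationary and is a sum of $Q$ planes, or of $2Q$ half-planes with a common boundary. It is \emph{flat} if it equals $Q$ times a linear map. Up to the end of Section \ref{s:cov} we work in the following setting, where $\eps_0=\eps_0(m,n,Q)$ is small. Constants may depend on $m,n,Q,\alpha,\Lambda$.

\begin{assumption}\label{ass}
The map $f\colon B_1\to\A_Q(\R^n)$ is Lipschitz, $\bG_f$ is stationary and $|Df|\le\eps_0$. There are $\alpha\in(0,\frac12)$ and $\Lambda\geq1$ such that:
\begin{itemize}
\item[(R1)] if $B_{2s}(x)\subset B_1$ and $\ell$ is affine with $|D\ell|\le1$, then
\[
\|D(f\ominus\ell)\|_{L^\infty(B_s(x))}\le\Lambda s^{-1}\|f\ominus\ell\|_{L^\infty(B_{2s}(x))};
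\]
\item[(R2)] for each $y\in Z:=\partial\Delta(f)\cap B_{1/2}$ there is a model cone $f_y$ with
\[
\G\big(f(y+x)\ominus\bar f(y),f_y(x)\big)\le\Lambda|x|^{1+2\alpha}\qquad\text{for }|x|<\tfrac12.
\]
\end{itemize}
We denote by $Z^\flat$ the set of $y\in Z$ for which $f_y$ is flat.
\end{assumption}

\begin{lemma}[Conical radius]\label{l:cone}
For each $y\in Z$ there are $\rho_y\ge0$, a unit vector $\nu_y$ and a matrix $P_y$ with $|P_y|\le\eps_0$ such that $w_y:=\mathring{f_y}$ satisfies
\begin{gather}
\rho_y^\alpha|x\cdot\nu_y|\le|w_y(x)|\le C\rho_y^\alpha|x|,\qquad\G(w(y+x),w_y(x))\le C|x|^{1+2\alpha},\label{e:cone}\\
|Df_l-P_y|\le C(\rho_y^\alpha+r^{2\alpha})\quad\text{a.e. in $B_r(y)$, for all $l$ and }r\le\tfrac14.\label{e:tilt}
\end{gather}
Moreover $Z^\flat=\{\rho_y=0\}$ is relatively closed in $B_{1/2}$, and $y\mapsto P_y$ is continuous on it.
\end{lemma}

\begin{lemma}[Comparison map]\label{l:comp}
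For every Lipschitz $\chi$ with compact support in $B_1$,
\begin{equation}\label{e:cacc}
\int\chi^2|Dw|^2\le C\int|\nabla\chi|^2|w|^2.
\end{equation}
For every ball $B\Subset B_1$ there is $u\in\bar f+W^{1,2}_0(B,\R^n)$, smooth in $B$, with the following properties.
\begin{itemize}
\item[(i)] $\int_B|D(\bar f-u)|^2\le C\int_B|Dw|^4$.
\item[(ii)] Let $|P|,\delta\le2\eps_0$ and $|Df_l-P|\le\delta$ in $B$ for all $l$. If $B_s(x)\subset B$ and $\int_B|Dw|^4\le\delta^2s^m$, then $|Du(x)-P|+s|D^2u(x)|\le C(m,n,Q)\delta$, and $\Div DF(Du)=0$ near $x$.
\end{itemize}
\end{lemma}

\begin{lemma}[Small height gives small gradient]\label{l:small}
Let $\gamma_0:=\frac1{3(m+2)}$. If $B_{4s}(x)\subset B_1$, $s\le\frac1{10}$ and $\int_{B_{4s}(x)}|w|^2\le s^{1/\gamma_0}$, then $|Dw|\le Cs$ a.e. in $B_{s^2}(x)$.
\end{lemma}

Given a Lipschitz $Q$-valued map $v$, fields $a,h$ of positive symmetric matrices of size $m$ and $n$, and a function $\sigma$, we set
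\begin{gather*}
U:=\sum_lh(v_l,v_l),\quad J_i:=\sum_lh(v_l,\partial_iv_l),\quad M_{ij}:=\sum_lh(\partial_iv_l,\partial_jv_l),\quad\be:=a^{ij}M_{ij},\\
\mathcal O(\varphi):=\int\varphi\sigma+a^{ij}J_i\partial_j\varphi,\qquad\mathcal I(X):=\int\be\Div X-2a^{ij}M_{ik}\partial_jX^k.
\end{gather*}

\begin{proposition}[Outer and inner variations]\label{p:lin}
Let $u$ be a smooth solution of $\Div DF(Du)=0$ in an open set $\Omega'\subset B_1$, with $|Du|\le1$. Let $v=f\ominus u$, $a=a(Du)$ and $h=h(Du)$. There is $\sigma$ with $|\sigma-\be|\le C|D^2u||v||Dv|$ such that, for all Lipschitz $\varphi,X$ with compact support in $\Omega'$,
\[
|\mathcal O(\varphi)|\le C\int|\varphi||Dv|^3+|\nabla\varphi||v||Dv|^2,\qquad|\mathcal I(X)|\le C\int|D^2u||X||Dv|^2+|DX||Dv|^3.
\]
\end{proposition}

\subsection{Proof of Lemma \ref{l:cone}}
Let $P_y$ be the slope of any one of the planes or half-planes of $f_y$. If $w_y=\sum_l\pt{L_l}$ with $L_l$ linear, let $\rho_y^\alpha$ be the largest of the operator norms $\|L_l\|$, and let $\nu_y$ be a direction attaining it.

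Otherwise the common boundary of the half-planes projects onto a hyperplane $\nu_y^\perp$. Let $e_l^\pm$ be the unit conormals of the $Q$ half-planes lying over $\{\pm x\cdot\nu_y>0\}$, and $\bar e^\pm$ their averages. Stationarity means $\bar e^+=-\bar e^-$, so
\[
\sum_l|e_l^+-\bar e^+|^2=Q(1-|\bar e^+|^2)=\sum_l|e_l^--\bar e^-|^2=:\vartheta^2.
\]
Since the slopes are bounded, $|w_y(x)|$ is comparable to $\vartheta|x\cdot\nu_y|$ and any two slopes differ by at most $C\vartheta$. We take $\rho_y^\alpha=c\vartheta$.

In both cases the first part of \eqref{e:cone} holds, and $|f_y(x)\ominus P_yx|\le C\rho_y^\alpha|x|$. Now (R2) gives the second part of \eqref{e:cone}, and (R1) gives \eqref{e:tilt}. The bound $|w(y+x)|\le C|x|^{1+2\alpha}$ passes to limits of flat points $y$, so $Z^\flat$ is closed. Continuity of $P_y$ on $Z^\flat$ follows from \eqref{e:tilt}.\qed

\subsection{Proof of Lemmas \ref{l:comp} and \ref{l:small}}
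We test the stationarity of $\bG_f$ with the fields $(x,z)\mapsto(0,\psi(x)+\varphi(x)z)$ and $(X(x),0)$. For Lipschitz $\psi,\varphi,X$ with compact support, this gives
\begin{gather}
\int\sum_lDF(Df_l):D(\psi+\varphi f_l)=0,\label{e:V1}\\
\int\sum_lF(Df_l)\Div X-DF(Df_l):(Df_l\,DX)=0.\label{e:V2}
\end{gather}

\begin{proof}[Proof of Lemma \ref{l:comp}]
Take $\varphi=\chi^2$ and $\psi=-\chi^2\bar f$ in \eqref{e:V1}. As $\sum_lw_l=0$, we get
\[
\int\sum_l\big(DF(Df_l)-DF(D\bar f)\big):D(\chi^2w_l)=0.
\]
This implies \eqref{e:cacc}, because $D^2F$ is close to the identity near $0$.

Let $F_*$ be obtained from $F$ by multiplying the quartic remainder $F(P)-1-\frac12|P|^2$ by a cutoff equal to $1$ for $|P|\le\eps_1$ and to $0$ for $|P|\ge2\eps_1$. Then $|D^2F_*-\Id|\le C\eps_1^2$ everywhere. We fix $\eps_1(m,n)$ small, and then $\eps_0\ll\eps_1$. Let $u$ minimize $\int_BF_*(Du)$ in $\bar f+W_0^{1,2}$. By \eqref{e:V1},
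\[
\int_B\big(DF_*(D\bar f)-DF_*(Du)\big):D(\bar f-u)=\int_B\Big(DF(D\bar f)-\frac1Q\sum_lDF(Df_l)\Big):D(\bar f-u).
\]
The last bracket is $O(|Dw|^2)$ since $\sum_lDw_l=0$. This proves (i).

Each $\partial_ku$ solves a linear system with coefficients $D^2F_*(Du)$, uniformly close to those of the Laplacian. For small $\eps_1$, the perturbative Calder\'on--Zygmund estimate puts $Du$ in $W^{1,2m}_{\rm loc}\subset C^{1/2}_{\rm loc}$, and then Schauder theory applies. Under the hypotheses of (ii), the mean of $|Du-P|^2$ on $B_s(x)$ is at most $C\delta^2$, by (i). The two estimates, applied to the columns of $Du-P$, give the bound in (ii). In particular $|Du(x)|<\eps_1$, so $F_*$ can be replaced by $F$ near $x$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:small}]
Let $u$ be the comparison map in $B_{2s}(x)$ and $v=f\ominus u$. By \eqref{e:cacc}, (i) and Poincar\'e's inequality, $\int_{B_{2s}(x)}|v|^2\le Cs^{3(m+2)}$. By (ii) with $P=0$ and $\delta=\eps_0$, we have $|Dv|+s|D^2u|\le C$ in $B_s(x)$. Averaging $|v|$ on balls of radius $s^3$, we find $|v|\le Cs^3$ in $B_{s/2}(x)$. If $\ell$ is the affine map tangent to $u$ at $x$, then $|f\ominus\ell|\le Cs^3$ in $B_{2s^2}(x)$. By (R1), $|Dw|\le|D(f\ominus\ell)|\le Cs$ in $B_{s^2}(x)$.
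\end{proof}

\subsection{Proof of Proposition \ref{p:lin}}
Let $\Pi:=DF(Du)$, so that $\Div\Pi=0$, and let $G(x,q):=F(Du+q)-F(Du)-\Pi:q$. We claim that
\begin{equation}\label{e:G}
\int\sum_lG_q:D(\varphi v_l)=0,\qquad\int\sum_lG\Div X-G_q:(Dv_l\,DX)+G_x\cdot X=0,
\end{equation}
where $G$ and its derivatives are evaluated at $(x,Dv_l)$. The first identity is \eqref{e:V1} with $\psi=-\varphi u$, combined with $\Div\Pi=0$.

Adding \eqref{e:V2} to \eqref{e:V1} with $\psi=Du\,X$ and $\varphi=0$ gives the second identity with $F(Du+q)$ in place of $G$. The term $F(Du)$ contributes a divergence. With $\zeta=\sum_lv_l$, the term $\Pi:q$ contributes $\int\partial_j\zeta^\mu\,\partial_k(\Pi^\mu_jX^k-\Pi_k^\mu X^j)$, which vanishes by antisymmetry in $j,k$. This proves \eqref{e:G}.

Differentiating $\log F=\frac12\log\det(\Id+P^TP)$ twice, and writing $K=P(\Id+P^TP)^{-1}$, we find
\[
D^2F(P)[q,q]=a^{ij}h_{\mu\nu}q_i^\mu q_j^\nu+c^{ij}_{\mu\nu}q_i^\mu q_j^\nu,\qquad c^{ij}_{\mu\nu}:=F(P)(K_i^\mu K_j^\nu-K_j^\mu K_i^\nu).
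\]
We have $G=\frac12D^2F(Du)[q,q]+O(|q|^3)$, $G_q=D^2F(Du)q+O(|q|^2)$ and $|G_x|\le C|D^2u||q|^2$. So it only remains to handle the terms in \eqref{e:G} containing $c$, which is antisymmetric both in $i,j$ and in $\mu,\nu$.

Put $\theta_j^{\mu\nu}=\sum_lv_l^\mu\partial_jv_l^\nu$ and $\omega_{ij}^{\mu\nu}=\sum_l(\partial_iv_l^\mu\partial_jv_l^\nu-\partial_jv_l^\mu\partial_iv_l^\nu)$. The current $\bG_v$ has no boundary over $\Omega'$ by \cite{DS2}, hence $\omega_{ij}=\partial_i\theta_j-\partial_j\theta_i$ as distributions. We now omit the indices $\mu,\nu$. The contribution of $c$ to the first identity is
\[
\int\tfrac12\varphi c^{ij}\omega_{ij}+c^{ij}\partial_i\varphi\,\theta_j=-\int\varphi\,\partial_ic^{ij}\,\theta_j,
\]
and we set $\sigma:=\be-\partial_ic^{ij}\theta_j$. The contribution of $c$ to twice the second identity is
\[
\int\tfrac12c^{ij}\omega_{ij}\partial_kX^k-c^{ij}\omega_{ik}\partial_jX^k.
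\]
Testing $\partial_k\omega_{ij}+\partial_i\omega_{jk}+\partial_j\omega_{ki}=0$ with $\frac12c^{ij}X^k$ gives
\[
\int\tfrac12\omega_{ij}\partial_k(c^{ij}X^k)-\omega_{ik}\partial_j(c^{ij}X^k)=0.
\]
So that contribution is bounded by $C\int|D^2u||X||Dv|^2$.\qed

\section{Frequency function and unique continuation}\label{s:uc}

The aim of this section is the following result.

\begin{theorem}[Strong unique continuation]\label{thm:uc}
Under Assumption \ref{ass}, suppose that $0\in Z^\flat$ and $P_0=0$. Then
\[
\liminf_{r\downarrow0}\frac{\int_{B_{64r}}|w|^2}{\int_{B_r}|w|^2}<\infty.
\]
\end{theorem}

We need one computation, which will be used again in Section \ref{s:freq}. It combines the variable coefficient frequency of Garofalo and Lin \cite{GL} with the weight used by Kukavica \cite{Kuk}. With the notation preceding Proposition \ref{p:lin}, let $\varpi:=a(x)x\cdot x/|x|^2$, $Y:=a(x)x/\varpi$ and
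\begin{gather*}
H(r):=\int_{B_r}\varpi U,\qquad I(r):=\frac1{2H(r)}\int_{B_r}(r^2-|x|^2)\sigma,\\
p(r):=\frac1{H(r)}\int_{B_r}\varpi\sum_l|Dv_l\,Y-I(r)v_l|_h^2.
\end{gather*}
The functions $H$ and $I$ are locally Lipschitz where $H>0$.

\begin{lemma}[Derivative of the frequency]\label{l:freq}
Let $a,h$ be Lipschitz with eigenvalues in $[\frac12,2]$, and let $\sigma$ be bounded. For almost every $r$ with $H(r)>0$ the following holds. Let $\kappa>0$ and $\kappa'=\min\{\kappa,1\}$. Assume that in $B_r$
\[
|a-\Id|+r|Da|+r|Dh|\le\kappa,\qquad r|\sigma-\be|\le\kappa\sqrt{U\be},
\]
and that for all Lipschitz $\varphi,X$ vanishing outside $B_r$
\[
|\mathcal O(\varphi)|\le\kappa'r^{-1}H(r)\|\nabla\varphi\|_\infty,\qquad|\mathcal I(X)|\le\frac\kappa r\int|X|\be+\kappa'r^{-2}H(r)\|DX\|_\infty.
\]
Then, with $C=C(m,n)$,
\begin{equation}\label{e:freq}
\Big|\frac{rH'}H-m-2I\Big|\le C\kappa,\qquad rI'\ge p-C\kappa(1+\kappa^2+|I|).
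\end{equation}
\end{lemma}

Note that $\kappa$ need not be small, and that the error is linear in $I$.

\subsection{Proof of Lemma \ref{l:freq}}
We have $Y\cdot x=|x|^2$ and $|DY-\Id|\le C\kappa$. Let $\varphi=\frac12(r^2-|x|^2)_+$, $\Xi=1+\kappa^2+|I|$, and
\[
b=\frac1H\int_{B_r}\varpi J\cdot Y,\quad d=\frac1H\int\varphi\be,\quad e=\frac{r^2}H\int_{B_r}\be,\quad\varrho=\frac1H\int_{B_r}\varpi M(Y,Y).
\]
The bound on $\mathcal O(\varphi)$ gives $|I-b|\le\kappa$. Moreover
\[
rH'=\int_{B_r}\Div(U\,ax)=(m+2b+O(\kappa))H,
\]
which proves the first inequality. Also $p=\varrho-2Ib+I^2=\varrho-I^2+O(\kappa\Xi)$.

The bound on $\sigma-\be$ gives $|d-I|\le C\kappa\sqrt d$. Hence $d\le C\Xi$ and $d=I+O(\kappa\Xi)$. Now take $X=\varphi Y$. Then $\Div X=(m+O(\kappa))\varphi-|x|^2$ and $a^{ij}M_{ik}\partial_jX^k=(1+O(\kappa))\varphi\be-\varpi M(Y,Y)$ in $B_r$. Since $r^2=2\varphi+|x|^2$ there, the bound on $\mathcal I(X)$ yields
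\[
e=md+2\varrho+O(\kappa d+\kappa)=mI+2I^2+2p+O(\kappa\Xi).
\]
In particular $\sqrt e\le C(\sqrt p+\Xi)$. Finally
\[
rI'=\frac{r^2}H\int_{B_r}\sigma-I\,\frac{rH'}H=e+O(\kappa\sqrt e)-I(m+2I+O(\kappa))=2p+O(\kappa\sqrt p+\kappa\Xi).
\]
Young's inequality concludes the proof.\qed

\subsection{Unique continuation: proof of Theorem \ref{thm:uc}}
Let $\Phi(t):=-\log\int_{B_{e^{-t}}}|w|^2$. It is finite because $0\in\partial\Delta(f)$, and it is continuous and nondecreasing. If the theorem fails, then
\begin{equation}\label{e:inf}
\Phi(t)/t\to\infty\qquad\text{as }t\to\infty.
\end{equation}
Assume this, and fix $\gamma=\gamma_0/6$ and $\theta=\gamma/4$.

\medskip\noindent\emph{Step 1: a three-ball inequality.} Let $t$ be large, let $1/\Phi(t)\le\tau\le1$, and suppose that
\[
t+\theta\tau\le t_1,\qquad t_1+\theta\tau\le t_2<t_3\le t+3\tau,\qquad\Phi(t_3)\le(1+\gamma)^2\Phi(t).
\]
We claim that, with $\eps=e^{-\alpha t}$,
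\begin{equation}\label{e:3ball}
\Phi(t_3)-\Phi(t_2)\le(1+C\eps)\frac{t_3-t_2}{t_2-t_1}\big(\Phi(t_2)-\Phi(t_1)\big)+\frac{C\eps}\tau.
\end{equation}

Put $R=e^{-t}$, $\sH=e^{-\Phi(t)}$ and $d=\theta\tau R/8$, so that $e^{-t_1}\le R-4d$. By \eqref{e:inf} we have $d,\eps\ge\sH^{o(1)}$ as $t\to\infty$, uniformly in $\tau$. Estimate \eqref{e:cacc} and Lemma \ref{l:small} with $s=\sH^{\gamma_0}$ give
\[
\int_{B_{R-d}}|Dw|^2\le\sH^{1-o(1)},\qquad\|Dw\|_{L^\infty(B_{R-d})}\le C\sH^{\gamma_0}.
\]
Let $u$ be the comparison map in $B_{R-d}$ and $v=f\ominus u$. By Lemma \ref{l:comp}(i),
\begin{equation}\label{e:super}
\int_{B_{R-d}}|Dw|^4+|D(\bar f-u)|^2+|\bar f-u|^2\le\sH^{1+2\gamma_0-o(1)}.
\end{equation}
By \eqref{e:tilt}, $|Df|\le\eps$ in $B_R$. So Lemma \ref{l:comp}(ii) shows that in $B_{R-2d}$ the map $u$ solves the minimal surface system and $|Du|+d|D^2u|\le C\eps$. In that ball $\int|Dv|^4\le\sH^{1+2\gamma_0-o(1)}$, and by Cauchy--Schwarz
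\begin{equation}\label{e:cubic}
\int_{B_{R-2d}}(|v|+|Dv|)|Dv|^2\le\sH^{1+\gamma_0-o(1)}.
\end{equation}

Let $H,I$ be associated with $v,a(Du),h(Du)$ and the function $\sigma$ of Proposition \ref{p:lin}. For $e^{-t_3}\le r\le e^{-t_1}$ we have $\int_{B_r}|w|^2\ge\sH^{1+\gamma_0/2}$. Since $|v|^2=|w|^2+Q|\bar f-u|^2$, \eqref{e:super} implies
\[
H(r)=(1+O(\eps))\int_{B_r}|w|^2.
\]
By \eqref{e:cubic} and Proposition \ref{p:lin}, Lemma \ref{l:freq} applies in this range with $\kappa=C\eps/\tau$.

Let $\psi(s):=m+2I(e^{-s})$. The first inequality in \eqref{e:freq} gives $\psi\ge-C\kappa$, because $H'\geq0$, and
\begin{equation}\label{e:incr}
\Phi(t_{i+1})-\Phi(t_i)=\int_{t_i}^{t_{i+1}}\psi+O(\eps),\qquad i=1,2.
\end{equation}
For a large constant $C_1$, the function $\tilde\psi=\psi+C_1(1+\kappa^2)$ dominates $c(1+\kappa^2+|I|)$. The second inequality in \eqref{e:freq} then gives $\tilde\psi'\le C\kappa\tilde\psi$. As $\kappa\tau=C\eps$, we obtain
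\[
\psi(s'')\le(1+C\eps)\psi(s')+C\eps(1+\kappa^2)\qquad\text{for }t_1\le s'\le s''\le t_3.
\]
We average over $s'\in[t_1,t_2]$, integrate over $s''\in[t_2,t_3]$ and use \eqref{e:incr}. This proves \eqref{e:3ball}.

\medskip\noindent\emph{Step 2: $\Phi(t+1)\le(1+\gamma)^2\Phi(t)$ for large $t$.} For large $k$, let $T_k$ be the first time at which $\Phi=(1+\gamma)^k$, and let $\tau_k=T_{k+1}-T_k$. We claim that for large $k$
\begin{equation}\label{e:tau}
\tau_k\ge(1+\gamma)^{-k}\quad\Longrightarrow\quad\tau_{k+1}\ge(1+\theta)\min\{\tau_k,1\}.
\end{equation}
If not, Step 1 applies with $\tau=\min\{\tau_k,1\}$, $t=T_{k+1}-\tau$, $t_1=t+\theta\tau$, $t_2=T_{k+1}$ and $t_3=T_{k+2}$. Dividing \eqref{e:3ball} by $\gamma(1+\gamma)^k$ gives
\[
1+\gamma\le(1+C\eps)\frac{1+\theta}{1-\theta}+C\eps\le1+\tfrac23\gamma+C\eps,
\]
which is false for large $k$.

Since $\Phi$ is finite, $\sum_k\tau_k=\infty$. So the hypothesis of \eqref{e:tau} holds for arbitrarily large $k$. By induction it holds from some index on, and eventually $\tau_k\ge1$. This proves the claim of Step 2.

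\medskip\noindent\emph{Step 3: conclusion.} By Step 2 we may use \eqref{e:3ball} for all large $t$, with $\tau=1$ and $t_i=t+\frac i4$. The increments $d_j=\Phi(\frac{j+1}4)-\Phi(\frac j4)$ therefore satisfy $1+d_{j+1}\le(1+Ce^{-\alpha j/4})(1+d_j)$. Hence they are bounded, which contradicts \eqref{e:inf}.\qed

\section{Frequency at collapsed points and blow-ups}\label{s:freq}

In this section and the next we add the following hypothesis.

\begin{assumption}\label{ass2}
For some $N_0\geq1$ and some $r_0\le\bar r$,
\[
0<\int_{B_{32r_0}}|w|^2\le N_0\int_{B_{r_0/2}}|w|^2.
\]
The small radius $\bar r$, and all constants from now on, depend only on $m,n,Q,\alpha,\Lambda,N_0$.
\end{assumption}

We treat the two dimensions $k\in\{m-2,m-1\}$ together. Set
\[
Z_{m-1}:=\{y\in Z\cap B_{r_0/4}:2\rho_y\le r_0\},\qquad Z_{m-2}:=Z^\flat\cap B_{r_0/4}.
\]
For $y\in Z_{m-1}$ let
\[
w^y(x):=h(P_y)^{1/2}\,w\big(y+a(P_y)^{1/2}x\big).
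\]
Let $H_y,I_y,p_y$ be the quantities of Section \ref{s:uc} for $v=w^y$, $a=\Id$, $h=\Id$ and $\sigma=|Dw^y|^2$. As $\eps_0$ is small, the ellipsoid $y+a(P_y)^{1/2}B_r$ lies between $B_{0.9r}(y)$ and $B_{1.1r}(y)$.

\begin{proposition}[Almost monotonicity]\label{p:mono}
There is $C_*$ such that $N(y,r):=I_y(r)+C_*r^\alpha$ satisfies, for $y\in Z_{m-1}$ and a.e. $r\in(\rho_y,r_0]$,
\begin{equation}\label{e:mono}
H_y(4r)\le CH_y(r),\qquad\Big|\frac{rH_y'}{H_y}-m-2N\Big|\le Cr^\alpha,\qquad r\,\partial_rN\ge p_y+r^\alpha.
\end{equation}
Moreover $1\le N(y,r)\le C$ for $2\rho_y\le r\le r_0$, and $N(y,r)\ge1+\alpha$ if $y\in Z_{m-2}$.
\end{proposition}

Fix $k$. We call $(y,r)$ \emph{admissible} if $y\in Z_k$, $r>0$ and $2\rho_y\le r\le r_0/100$. In that case we put
\[
W(y,r):=N(y,16r)-N(y,r)\ge cr^\alpha.
\]

\begin{proposition}[Approximating plane]\label{p:plane}
For every ball $B_r(x)$ there is an affine $k$-plane $L$ such that $\dist(y,L)^2\le Cr^2W(y,r)$ for all $y\in B_r(x)$ with $(y,r)$ admissible.
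\end{proposition}

Points $z_0,\dots,z_k$ are \emph{$s$-independent} if each $z_i$, $i\geq1$, has distance at least $s$ from the affine span of the previous ones.

\begin{proposition}[Propagation of the frequency]\label{p:prop}
For all $\vartheta,\delta>0$ there is $\eta>0$ with the following property. Let $(y,r)$ be admissible and $E\in\R$. Let $z_0,\dots,z_k\in B_r(y)$ be $\vartheta r$-independent, with $(z_i,r)$ admissible and
\[
E-\eta\le N(z_i,r)\le N(z_i,16r)\le E.
\]
Then $N(y,s)\ge E-\delta$ whenever $\max\{r/2,2\rho_y\}\le s\le r_0$.
\end{proposition}

\subsection{Almost monotonicity: proof of Proposition \ref{p:mono}}
Let $\rho_y<r\le4r_0$. By \eqref{e:tilt}, $|Df_l-P_y|\le Cr^\alpha$ in $B_{3r}(y)$. Let $u$ be the comparison map in $B_{2r}(y)$ and $v=f\ominus u$. Lemma \ref{l:comp} gives
\begin{gather*}
|Du-P_y|+r|D^2u|+|Dv|\le Cr^\alpha\quad\text{in }B_{3r/2}(y),\\
\int_{B_{2r}(y)}|\bar f-u|^2+r^2|D(\bar f-u)|^2\le Cr^{2+2\alpha}\int_{B_{2r}(y)}|Dw|^2\le Cr^{2\alpha}H_y(4r).
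\end{gather*}
Since $\sum_lw_l=0$, the quantities $J,M$ of $v$ equal those of $w$ plus $Q$ times those of $\bar f-u$. In Proposition \ref{p:lin} we may therefore replace $v$ by $w$, $\sigma$ by $\be$, and the coefficients by their values at $P_y$, up to controlled errors. After the linear change of variables, the functionals $\mathcal O,\mathcal I$ of $w^y$ satisfy
\begin{equation}\label{e:frozen}
|\mathcal O(\varphi)|\le Cr^{\alpha-1}H_y(4r)\|\nabla\varphi\|_\infty,\qquad|\mathcal I(X)|\le Cr^{\alpha-2}H_y(4r)\|DX\|_\infty
\end{equation}
for $\varphi,X$ vanishing outside $B_r$. Thus \eqref{e:freq} holds with $\kappa=Cr^\alpha H_y(4r)/H_y(r)$, as long as this number is at most $1$. In that case $I_y\ge-C$.

Assumption \ref{ass2} gives $0<H_y(16r_0)\le2N_0H_y(r_0)$. If $\bar r$ is small, we can integrate the first inequality of \eqref{e:freq} over $[r_0,4r_0]$. We find $r_1$ in this interval with $I_y(r_1)\le N_1:=1+\log(2N_0)$.

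Let $N_2=4N_0\,4^{m+2N_1+3}$. Consider the largest interval $(r_*,r_1]\subset(\rho_y,r_1]$ on which $I_y(r)<N_1+1$ and $H_y(4r)<N_2H_y(r)$. On this interval $rI_y'\ge p_y-Cr^\alpha$, with $C$ depending on $N_1,N_2$. For small $\bar r$ it follows that $I_y\le N_1+\frac12$ and $rH_y'/H_y\le m+2N_1+3$, whence $H_y(4r)\le\frac12N_2H_y(r)$. By continuity $r_*=\rho_y$. This proves \eqref{e:mono} and the upper bound on $N$, for any sufficiently large $C_*$.

If $\rho_y=0$, then $H_y(r)\le Cr^{m+2+4\alpha}$ by \eqref{e:cone}, and \eqref{e:mono} forces $N(y,0^+)\ge1+2\alpha$. If $\rho=\rho_y>0$, then \eqref{e:cone} shows that at scale $\rho$ the map $w$ is close in $L^2$ to the $1$-homogeneous map $w_y$, with relative error $C\rho^\alpha$. Therefore $H_y(2\rho)\ge2^{m+2}(1-C\rho^\alpha)H_y(\rho)$, and $I_y(r)\ge1-C\rho^\alpha$ for some $r\in(\rho,2\rho)$. This $C$ does not depend on $C_*$, so $N(y,2\rho)\ge1$ if $C_*$ is large.\qed

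\subsection{Homogeneous measure solutions}
A \emph{measure solution} is a pair $(U,M)$, where $U\in W^{1,1}(B_4)$, $\int_{B_4}U=1$ and $M$ is a symmetric matrix of Radon measures on $B_4$, such that
\[
\Delta U=2\tr M,\qquad\Div\big((\tr M)\Id-2M\big)=0,\qquad\Gamma:=\begin{pmatrix}M&\frac12\nabla U\\ \frac12\nabla U^T&U\end{pmatrix}\ge0.
\]
A continuous field $(\xi,c)\colon B_4\to\R^m\times\R$ is \emph{null} if the quadratic form $\Gamma$ vanishes on it. Since $\Gamma\ge0$, this is equivalent to the linear conditions
\begin{equation}\label{e:null}
M\xi+\tfrac c2\nabla U=0,\qquad\xi\cdot\nabla U+2cU=0.
\end{equation}

\begin{lemma}\label{l:rigid}
Let $(U,M)$ be a measure solution for which $(x,-\lambda)$ is null, with $\lambda>0$. Let $V$ be the space of constant null fields. Then $V\subset\R^m\times\{0\}$, and $U$ is $2\lambda$-homogeneous and invariant along $V$. Furthermore:
\begin{itemize}
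\item[(i)] $\dim V\le m-1$, and equality implies $\lambda=1$;
\item[(ii)] if $\dim V=m-2$, $y\in B_4$ and $\int_{B_t(y)}U=o(t^{m+2})$ as $t\to0$, then $y\in V$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{e:null}, $x\cdot\nabla U=2\lambda U$ and $Mx=\frac\lambda2\nabla U$. If $(\xi,c)\in V$, the two terms in $\xi\cdot\nabla U+2cU=0$ have different homogeneities. Hence $c=0$, $\xi\cdot\nabla U=0$ and $M\xi=0$.

As $U$ is not constant, $\dim V\le m-1$. If $V=\nu^\perp$, then $M=(\tr M)\nu\otimes\nu$, so $(\Id-2\nu\otimes\nu)\nabla\tr M=0$. Thus $\tr M$ is constant and $U$ is a polynomial of degree at most $2$ in $x\cdot\nu$. Being nonnegative and homogeneous of positive degree, it has degree $2$. This proves (i).

For (ii), use polar coordinates $(\varrho,\phi)$ in $V^\perp$ and write $U=\varrho^{2\lambda}g(\phi)$. Away from $V$ we have, as distributions,
\[
M_{\varrho\varrho}=\lambda^2\varrho^{2\lambda-2}g,\qquad M_{\varrho\phi}=\tfrac\lambda2\varrho^{2\lambda-2}g',\qquad\tr M=\varrho^{2\lambda-2}\big(2\lambda^2g+\tfrac12g''\big).
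\]
Applying the symmetric divergence-free tensor $(\tr M)\Id-2M$ to the rotation field $\varrho e_\phi$, we get the divergence-free field $-\varrho^{2\lambda-1}(\lambda g'e_\varrho+\frac12g''e_\phi)$. Hence
\[
g'''+4\lambda^2g'=0,
\]
and $g$ is smooth. If $y\notin V$, then $U\ge0$ and the hypothesis force $g=g'=g''=0$ at the angle of $y$. Then $g\equiv0$, a contradiction.
\end{proof}

\subsection{Blow-ups: proof of Propositions \ref{p:plane} and \ref{p:prop}}
For $(z,r)$ admissible, let $\hat w$ be the multiple of $w^z(r\,\cdot)$ with $\int_{B_4}|\hat w|^2=1$. Write $\hat y=r^{-1}a(P_z)^{-1/2}(y-z)$. If $(y,r)$ is admissible and $|y-z|\le2r$, then
\begin{equation}\label{e:pinch}
\int_{B_4}\sum_l\big|D\hat w_l(x)(x-\hat y)-N(y,r)\hat w_l(x)\big|^2dx\le CW(y,r).
\end{equation}
Indeed, by \eqref{e:mono} there is $s\in[8r,16r]$ with $p_y(s)+s^\alpha\le CW(y,r)$. Then also $|I_y(s)-N(y,r)|\le CW(y,r)$. The radial derivative about $y$ is unchanged by linear changes of variables. The ellipsoid of radius $s$ about $y$ contains that of radius $4r$ about $z$, and $H_y(s)\le CH_z(64r)\le CH_z(4r)$. Since $W$ is bounded, \eqref{e:pinch} follows.

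Now take any sequence of maps satisfying Assumptions \ref{ass} and \ref{ass2} with the same constants, and admissible pairs with $W(z_j,r_j)\to0$. Then $r_j\to0$. By \eqref{e:cacc} and \eqref{e:mono}, the maps $\hat w_j$ are bounded in $W^{1,2}(B_4)$. Along a subsequence,
\[
|\hat w_j|\to\sqrt U\text{ in $L^2$ and weakly in }W^{1,2},\quad\sum_l(D\hat w_j)_l^T(D\hat w_j)_l\overset*\rightharpoonup M,\quad N(z_j,r_j)\to\lambda.
\]
The forms $(\xi,c)\mapsto\sum_l|(D\hat w_j)_l\xi+c(\hat w_j)_l|^2$ converge weakly-$*$ to $\Gamma$, so $\Gamma\geq0$. By \eqref{e:frozen}, $(U,M)$ is a measure solution. By \eqref{e:pinch} with $y=z_j$, the field $(x,-\lambda)$ is null. We have $\lambda\ge1$, and $\lambda\ge1+\alpha$ if $k=m-2$. For both values of $k$, Lemma \ref{l:rigid}(i) gives
\begin{equation}\label{e:dim}
\dim V\le k.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:plane}]
Consider on $\R^{m+1}$ the quadratic form
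\[
q(\xi,c)=\int_{B_4}\sum_l|D\hat w_l\xi+c\hat w_l|^2.
\]
There is $\eta_0>0$ such that, if $W(z,r)<\eta_0$, at most $k$ eigenvalues of $q$ are smaller than $\eta_0$. Otherwise a limit as above would have $k+1$ orthonormal constant null fields, against \eqref{e:dim}.

Among the points $y$ in the statement choose $z$ with $W(z,r)\le2\inf_yW(y,r)$. If $W(z,r)\ge\eta_0$, any plane through $x$ works. If not, we combine \eqref{e:pinch} for $y$ and for $z$ to obtain
\[
q\big(\hat y,N(y,r)-N(z,r)\big)\le CW(y,r).
\]
So this vector lies within $CW(y,r)^{1/2}$ of the span of the first $k$ eigenvectors of $q$. It remains to project onto $\R^m$ and scale back.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:prop}]
Take counterexamples with $\eta\to0$ and blow up at $z=z_0$. Then $E\to\lambda$. By \eqref{e:pinch}, the fields $(x-\hat z_i,-\lambda)$ are null in the limit. So $V$ contains the independent vectors $\hat z_1,\dots,\hat z_k$, and $\dim V=k$.

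If $k=m-1$, then $\lambda=1$ by Lemma \ref{l:rigid}(i). Since $N(y,s)\ge1$, this is a contradiction.

If $k=m-2$, Proposition \ref{p:mono} gives $H_y(tr)\le Ct^{m+2+2\alpha}H_y(r)$ for $t\le1$. In the limit $\int_{B_t(\hat y)}U\le Ct^{m+2+2\alpha}$ for small $t$, so $\hat y\in V$ by Lemma \ref{l:rigid}(ii). Since $|P_y-P_{z_0}|\le Cr^{2\alpha}\to0$,
\[
\frac{H_y(r/2)}{H_y(r/4)}\to\frac{\int_{B_{1/2}(\hat y)}U}{\int_{B_{1/4}(\hat y)}U}=2^{m+2\lambda}.
\]
By \eqref{e:mono}, $\liminf N(y,r/2)\ge\lambda$, again a contradiction.
\end{proof}

\section{Covering argument}\label{s:cov}

We now reach the quantitative form of our results.

\begin{theorem}[Local estimates]\label{thm:loc}
Under Assumptions \ref{ass} and \ref{ass2}, $Z^\flat\cap B_{r_0/4}$ is countably $(m-2)$-rectifiable, and for $0<s\le r_0$
\[
\cN(Z\cap B_{r_0/4},s)\le C(r_0/s)^{m-1},\qquad\cN(Z^\flat\cap B_{r_0/4},s)\le C(r_0/s)^{m-2}.
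\]
\end{theorem}

Its proof rests on a packing estimate. The division into good and bad balls comes from the work of Naber and Valtorta.

\begin{proposition}[Packing]\label{p:pack}
Let $k\in\{m-2,m-1\}$, $R_0\le r_0$, and let $Y\subset B_{R_0}(x_0)$ be finite. Suppose that the balls $B_{r_y}(y)$, $y\in Y$, are disjoint, with $(y,r_y)$ admissible and $r_y\le R_0$. Then $\sum_{y\in Y}r_y^k\le CR_0^k$.
\end{proposition}

\subsection{Packing: proof of Proposition \ref{p:pack}}
Say that $(Y',R)$ has \emph{level} $E$ if $\emptyset\neq Y'\subset Y$, $\diam Y'<R\le10^{-4}r_0$, and every $y\in Y'$ satisfies $r_y\le R$ and $N(y,10^4R)\le E$. Let $\fm(E)$ be the supremum of $R^{-k}\sum_{Y'}r_y^k$ over such pairs. Then $\fm(E)\le\#Y<\infty$, and $\fm(E)=0$ for $E<1$. We will find $\eta>0$ and $C$, independent of $Y$, such that
\begin{equation}\label{e:rec}
\fm(E)\le C+C\fm(E-\eta)+\tfrac12\fm(E).
\end{equation}
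Since $N\le C$, finitely many iterations bound $\fm$. The proposition follows: only boundedly many $y$ have $r_y>10^{-4}R_0$, and the others can be split into boundedly many sets of diameter less than $10^{-4}R_0$.

Let $\delta>0$ and $0<\vartheta\le10^{-4}$ be chosen below, and let $\eta$ be given by Proposition \ref{p:prop}. Fix $(Y',R)$ of level $E$.

\medskip\noindent\emph{Step 1: stopping radii.} For $y\in Y'$ and $r_y\le s\le R$, call $B_s(y)$ \emph{bad} if the set
\[
F(y,s)=\{z\in Y'\cap B_s(y):r_z\le s,\ N(z,s)>E-\eta\}
\]
does not contain $k+1$ points that are $\vartheta s$-independent. Let $s_y$ be the largest $s=2^{-j}R\ge r_y$, $j\geq0$, for which $B_s(y)$ is bad. If there is none, let $s_y=r_y$. We claim that
\begin{equation}\label{e:local}
\sum_{z\in Y'\cap B_{s_y}(y)}r_z^k\le\big(C(m,\vartheta)+C(m)\fm(E-\eta)+C(m)\vartheta\,\fm(E)\big)s_y^k.
\end{equation}
If $s_y=r_y$, the ball contains no other point of $Y$. Otherwise it is bad. Write $s=s_y$. By disjointness all its points have $r_z\le s$, and we divide them into three groups.
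\begin{itemize}
\item At most $C(m,\vartheta)$ points have $r_z>\vartheta s$.
\item The remaining points outside $F(y,s)$ form $C(m)$ sets of diameter less than $10^{-4}s$. With that radius, each has level $E-\eta$.
\item The set $F(y,s)$ lies within $\vartheta s$ of an affine $(k-1)$-plane, and is empty if $k=0$. So its remaining points form $C(m)\vartheta^{1-k}$ sets of diameter less than $\vartheta s$. With that radius, each has level $E$.
\end{itemize}
This proves \eqref{e:local}.

If $s_y=R$ for some $y$, then $B_{s_y}(y)\supset Y'$ and we set $Y''=\{y\}$. Otherwise every $y\in Y'$ has a ball which is not bad, with radius in $(s_y,2s_y]$. Proposition \ref{p:prop} then gives
\begin{equation}\label{e:pinched}
N(y,s_y)\ge E-\delta\qquad\forall y\in Y'.
\end{equation}
In this case we use Vitali's lemma to choose $Y''\subset Y'$ such that the balls $B_{s_y/5}(y)$, $y\in Y''$, are disjoint and the balls $B_{s_y}(y)$ cover $Y'$.

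\medskip\noindent\emph{Step 2: $\sum_{Y''}s_y^k\le C(m)R^k$, if $\delta$ is small independently of $\vartheta$.} We may assume $\#Y''\ge2$, so that \eqref{e:pinched} holds. Call a ball \emph{large} if it contains at least two points of $Y''$. If $B_r(x)$ is large and $r\le2R$, each $y\in Y''\cap B_r(x)$ has $s_y\le10r$. Hence $(y,10r)$ is admissible and $W(y,10r)\le\delta$.

If $k=0$, take two points of $Y''$ at distance $r$ and the ball of radius $r$ about their midpoint. Proposition \ref{p:plane} gives $r^2\le C\delta r^2$, which is impossible for small $\delta$.

Let $k\ge1$ and $\mu=\sum_{Y''}(s_y/5)^k\delta_y$. Let $\Theta<\infty$ be the supremum of $r^{-k}\mu(B_r(x))$ over large balls. The number $\beta_\mu(x,r)$ of Appendix \ref{app} vanishes unless $B_r(x)$ is large. In that case, for $r\le2R$, Proposition \ref{p:plane} gives
\[
\beta_\mu(x,r)^2\le Cr^{-k}\int_{B_r(x)}W(y,10r)\mathbf 1_{\{s_y\le10r\}}\,d\mu(y).
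\]
Also, by monotonicity and \eqref{e:pinched},
\[
\int_{s_y/10}^{2R}W(y,10s)\frac{ds}s\le\log16\,\big(N(y,320R)-N(y,s_y)\big)\le3\delta.
\]
A ball containing a large ball is large. So Fubini's theorem yields, for all $x$ and $r\le2R$,
\[
\int_{B_r(x)}\int_0^r\beta_\mu(z,s)^2\frac{ds}s\,d\mu(z)\le C\delta\,\Theta^2r^k.
\]
We apply Theorem \ref{thm:reif}, rescaled, to the restriction of $\mu$ to each large ball of radius at most $R$. These balls suffice to compute $\Theta$, because one of radius $R$ contains $Y''$. We get $\Theta\le C(m)(1+(C\delta)^{1/2}\Theta)$. For small $\delta$ this gives $\Theta\le C(m)$, which proves Step 2.

\medskip
Summing \eqref{e:local} over $Y''$ and choosing $\vartheta=\vartheta(m)$ small, we obtain \eqref{e:rec}.\qed

\subsection{Local estimates: proof of Theorem \ref{thm:loc}}
We may assume $s\le r_0/100$.

\medskip\noindent\emph{Flat points.} Let $k=m-2$. Proposition \ref{p:pack}, applied to maximal disjoint families of balls of equal radius, gives $\cN(Z_k\cap B_r(x),s)\le C(r/s)^k$ for $s\le r\le r_0$. This is the claimed bound. It also shows that the restriction $\mu$ of $\Ha^k$ to $Z_k$ satisfies $\mu(B_r(x))\le Cr^k$.

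If $k=0$ the set is finite. If $k\ge1$, note that $W$ is continuous on $Z_k\times(0,r_0/100]$ by Lemma \ref{l:cone}. Proposition \ref{p:plane} and Fubini's theorem give
\[
\int\int_0^{r_0/100}\beta_\mu(x,r)^2\frac{dr}r\,d\mu(x)\le C\int\int_0^{r_0/100}W(y,r)\frac{dr}r\,d\mu(y)\le C\mu(\R^m).
\]
Rectifiability follows from Theorem \ref{thm:AT}.

\medskip\noindent\emph{All points.} We first claim that, for any fixed $c_0>0$ and for $\bar r$ small,
\begin{equation}\label{e:below}
\cN\big(\{z\in Z\cap B_d(x):\rho_z\ge c_0d\},s\big)\le C(d/s)^{m-1}\qquad\text{for }s\le d\le r_0.
\end{equation}
For $z,z'$ in this set we have $w(z')=Q\pt0$, so \eqref{e:cone} gives
\[
(c_0d)^\alpha|(z'-z)\cdot\nu_z|\le C|z'-z|^{1+2\alpha}.
\]
Hence $|(z'-z)\cdot\nu_z|\le\frac14|z'-z|$. Split the set into $C(m)$ pieces on which $\nu_z$ oscillates by at most $\frac14$. Each piece is a $1$-Lipschitz graph over a subset of a hyperplane, and \eqref{e:below} follows.

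The points with $\rho_y>r_0/200$ are covered by \eqref{e:below} with $d=r_0$. For the others, $r_y=\max\{2\rho_y,s\}$ is admissible with $k=m-1$. By Vitali's lemma and Proposition \ref{p:pack}, they are covered by balls $B_{5r_y}(y)$ with $\sum r_y^{m-1}\le Cr_0^{m-1}$. It is enough to show that $\cN(Z\cap B_{5r_y}(y),s)\le C(r_y/s)^{m-1}$.

This is clear if $r_y=s$. If $r_y=2\rho_y$ and $z\in Z\cap B_{10\rho_y}(y)$, we use \eqref{e:cone} at $y$ and at $z$:
\[
\rho_y^{1+\alpha}-C\rho_y^{1+2\alpha}\le|w(y+\rho_y\nu_y)|\le C\rho_z^\alpha\rho_y+C\rho_y^{1+2\alpha}.
\]
So $\rho_z\ge c\rho_y$, and \eqref{e:below} applies with $d=10\rho_y$.\qed

\section{Proof of Theorems \ref{thm:Q} and \ref{thm:main}}\label{s:end}

We first connect Definition \ref{def:reg} with Assumption \ref{ass}.

\begin{lemma}\label{l:red}
Let $\mathcal V$ be $\eps$-regular up to multiplicity $Q$. There are $\alpha,\Lambda$ such that the following holds for every $V\in\mathcal V$ sufficiently close, as a varifold, to $Q$ times $\pi_0$. After a dilation by the factor $100$, $V$ agrees in $\bB_{10}\cap\bC_1$ with the graph of a map $f$ satisfying Assumption \ref{ass}. Its singular points of density at least $Q$ over $B_{1/2}$ are exactly the points over $Z$. Those with planar tangent cone are exactly the points over $Z^\flat$.
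\end{lemma}

\begin{proof}
Property (a), applied after a dilation by $2$, provides $f$ with $|Df|\le\eps_0$. By monotonicity, all the balls considered below have mass ratio less than $Q+\frac12$.

For (R1), let $\omega=s^{-1}\|f\ominus\ell\|_{L^\infty(B_{2s}(x))}$. There is nothing to prove unless $\omega$ is small. In that case we apply (a) in the balls $\bB_{s/2}(x',\ell(x'))$, $x'\in B_s(x)$, with the graph of $\ell$ as reference plane. It shows that the tangent planes of $V$ over $B_s(x)$ are within $C\omega$ of that plane, which is (R1).

A point through which fewer than $Q$ sheets pass has density less than $Q$, as $\eps_0$ is small. Over the interior of $\Delta(f)$ the graph is regular, by Allard's theorem. Conversely, a point $p$ over $y\in Z$ is singular: near a regular point the support is a single-valued graph. By Theorem \ref{thm:known}(i) and (b), the maps $f_{y,r}$ converge to a model cone $f_y$ with graph $\mathbf T_p$. In particular the density at $p$ is $Q$. This proves the last two assertions.

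It remains to check (R2). Let $q$ be a point of the graph with $|q-p|\le r/2$, and let $d=\dist(q,p+\mathbf T_p)$. Since $\|V\|(\bB_{d/2}(q))\ge cd^m$, (c) gives $d\le Cr^{1+2\alpha}$ with $\alpha=\alpha'/(m+2)$. Fix $x$. For every $t\in(0,1]$, the values of $f_{y,t}(x)$ then lie in the union of the closed balls of radius $C|x|^{1+2\alpha}$ about the values of $f_y(x)$. The number of values in each connected component of this union is independent of $t$, by continuity. Letting $t\to0$, it equals the corresponding number for $f_y(x)$. Taking $t=1$ gives (R2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:Q}}
After translating, rotating and dilating, Lemma \ref{l:red} applies with $p=0$, $0\in Z^\flat$ and $P_0=0$. By Theorem \ref{thm:uc} there is $N_0$ such that the inequalities in Assumption \ref{ass2} hold strictly for arbitrarily small $r_0$. We choose such an $r_0\le\bar r$ and apply Theorem \ref{thm:loc}.\qed

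\subsection{Stability of the estimates}
From now on $Q=2$ and $L=\Lip(f)$. By a \emph{solution} we mean an $L$-Lipschitz $2$-valued map with stationary graph. For a solution $g$, let $K(g)$ be the set of points of $\Delta(g)$ at which no tangent map is a model cone.

\begin{lemma}\label{l:stable}
Let $g$ be a solution on a ball, with $\mathring g\not\equiv2\pt0$, and let $x\notin K(g)$. There are $r,\delta,C>0$ such that every solution $g'$ with $\sup\G(g,g')<\delta$ satisfies $K(g')\cap B_r(x)=\emptyset$ and
\[
\cN(\Delta(g')\cap B_r(x),s)\le Cs^{1-m},\qquad\cN(\cB(g')\cap B_r(x),s)\le Cs^{2-m}\qquad\forall s\in(0,1].
\]
\end{lemma}

\begin{proof}
If $x\notin\Delta(g)$, the sets are empty for small $r$ and $\delta$. If a tangent map at $x$ is a non-flat model cone, we apply Theorem \ref{thm:known}(iii) at a small fixed scale.

Suppose a tangent map at $x$ is flat. For small $\delta$, the points of $\Delta(g)$ and $\Delta(g')$ are singular and have density at least $2$, by Theorem \ref{thm:known}(iv). After a fixed rigid motion and dilation, Lemma \ref{l:red} applies to both graphs, by \cite{BKMW}. It gives maps $\tilde g$ and $\tilde g'$ satisfying Assumption \ref{ass} with the same constants. By Theorem \ref{thm:known}(i), $\tilde g'\to\tilde g$ uniformly as $\delta\to0$.

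Choose $N_0$ and $r_0$ for $\tilde g$ as in the proof of Theorem \ref{thm:Q}. For small $\delta$, Assumption \ref{ass2} holds for $\tilde g'$ with the same $N_0$ and $r_0$. We conclude by Theorem \ref{thm:loc} and (R2), projecting back to the original domain.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Rectifiability of $\cB(f)$ follows from Theorem \ref{thm:Q} and \cite{BKMW}. The rest of the proof is divided into four steps. The iteration in Step 3 is modeled on Han, Hardt and Lin \cite{HHL}.

\medskip\noindent\emph{Step 1: the set $\LO(f)$.} By Allard's theorem, a nonlinear single-valued stationary cone has density at least $1+\eps(m,n)$ at the vertex. So limits of such cones are nonlinear, and a diagonal argument shows that $\LO(f)$ is closed. A point of $\LO(f)$ lies in $\Delta(f)$ and has density greater than $2$, by the monotonicity formula. Thus $\LO(f)\subset K(f)$. The remaining assertions on $\LO(f)$ follow from Theorem \ref{thm:known}(ii) and (v).

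The estimates are local, so we fix a ball $B\Subset\Omega\setminus\LO(f)$ and prove them near its center $x_0$. In Steps 2 and 3 we assume $\mathring f\not\equiv2\pt0$ in $B$, and we estimate $\Delta(f)$ and $\cB(f)$. By Lemma \ref{l:stable} we may suppose in those steps that $x_0\in K(f)$, so that $m\ge3$.

\medskip\noindent\emph{Step 2: a compact class.} Let $\mathscr G$ be the closure, under uniform convergence on $B_2$, of $\{f_{x,r}:B_{2r}(x)\subset B\}$. It is a compact set of solutions, and $g_{x,r}\in\mathscr G$ whenever $g\in\mathscr G$ and $B_{2r}(x)\subset B_2$.

There is $c>0$ such that every tangent map $g_0$ of any $g\in\mathscr G$ at a point of $K(g)$ satisfies $\sup_{B_1}|\mathring{g_0}|\ge3c$. Otherwise a sequence of such cones converges to $2\pt u$, with $u$ $1$-homogeneous. If $u$ is linear, they are eventually model cones by Definition \ref{def:reg}(b), which is excluded. If $u$ is not linear, a diagonal argument gives a point of $\LO(f)$ in $\overline B$, which is also excluded.

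Consider the compact set
\[
\mathscr F:=\{g\in\mathscr G:g(0)=2\pt0,\ \textstyle\sup_{B_1}|\mathring g|\ge c\}.
\]
It contains $f_{x_0,r}$ for small $r$.

\medskip\noindent\emph{Step 3: uniform bounds on $\mathscr F$.} Write $S_{m-1}(g)=\Delta(g)\cap\overline B_1$ and $S_{m-2}(g)=\cB(g)\cap\overline B_1$. Let $g\in\mathscr F$. The set $K(g)\cap\overline B_1$ is compact by Lemma \ref{l:stable}, and it is $\Ha^{m-2}$-null. At each of its points $x$ we have $\sup_{B_r(x)}|\mathring g|>2cr$ for all $r$ below a threshold depending on $x$. We split the set into countably many parts according to this threshold, cover each part, and extract a finite subcover. This gives balls $B_{r_i}(x_i)$, centered on the set and covering it, with
\[
r_i\le\tfrac1{10},\qquad\sum_i(2r_i)^{m-2}\le\tfrac12,\qquad\sup_{B_{r_i}(x_i)}|\mathring g|>2cr_i.
\]
We cover the rest of $\overline B_1$ by finitely many balls from Lemma \ref{l:stable}.

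Let $g'\in\mathscr F$ be close to $g$. Whenever $\Delta(g')$ meets $B_{r_i}(x_i)$, choose $x_i'$ in the intersection. Then $g_i':=g'_{x_i',2r_i}\in\mathscr F$. For $k\in\{m-2,m-1\}$ we obtain
\[
\cN(S_k(g'),s)\le Cs^{-k}+\sum_i\cN\Big(S_k(g_i'),\frac s{2r_i}\Big).
\]
By compactness of $\mathscr F$, such an inequality holds for every $g'\in\mathscr F$, with a uniform $C$ and with all $r_i$ at least some $s_0>0$. Let
\[
\Psi(t):=\sup\{s^k\cN(S_k(g),s):g\in\mathscr F,\ t\le s\le1\}<\infty.
\]
Using the inequality for $s\le s_0$ and the trivial bound for $s>s_0$, we get $\Psi(t)\le C+\frac12\Psi(t)$. So $\Psi$ is bounded. This gives the bound $Cs^{1-m}$ for $\Delta(f)$ and $Cs^{2-m}$ for $\cB(f)$ near $x_0$.

\medskip\noindent\emph{Step 4: singularities of a single sheet.} For single-valued $L$-Lipschitz maps $u$ on $B_2$ with stationary graph we have, uniformly,
\begin{equation}\label{e:single}
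\cN(\Sing(u)\cap\overline B_1,s)\le Cs^{2-m}.
\end{equation}
The set is empty if $m\le3$. In general we repeat Step 3 on the compact class of all such maps with $u(0)=0$. Here $\Sing(u)$, which is $\Ha^{m-2}$-null, replaces $K(g)$, and Allard's theorem replaces Lemma \ref{l:stable}.

If $f=2\pt u$ in $B$, then $\cB(f)\cap B=\emptyset$ by Allard's theorem, and \eqref{e:single} concludes the proof. If $x_0\notin\Delta(f)$, we apply \eqref{e:single} to the two sheets near $x_0$.

In the remaining case, consider the points of $\Sing(f)$ near $x_0$. By the bound for $\Delta(f)$, those within distance $8s$ of $\Delta(f)$ are covered by $Cs^{1-m}$ balls of radius $s$. For $d=2^js$, $j\ge3$, those at distance between $d$ and $2d$ are covered by $Cd^{1-m}$ balls of radius $d/4$ centered among them. On each doubled ball, $f$ is the sum of two single-valued maps with disjoint, hence stationary, graphs. By \eqref{e:single}, the total number of balls of radius $s$ needed is at most
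\[
Cs^{1-m}+C\sum_dd^{1-m}(d/s)^{m-2}\le Cs^{1-m}.
\]
This completes the proof.\qed

\appendix
\section{Quoted results}\label{app}

For a Radon measure $\mu$ on $\R^m$ and $1\le k\le m-1$, let
\[
\beta_\mu(x,r)^2:=\inf_Lr^{-k-2}\int_{B_r(x)}\dist(y,L)^2\,d\mu(y),
\]
where $L$ ranges over affine $k$-planes.

\begin{theorem}[Naber--Valtorta \cite{NV1}; see also \cite{Mis}]\label{thm:reif}
Let $B_{r_j}(x_j)$ be finitely many disjoint balls with $x_j\in B_1$ and $r_j\le2$, and let $\mu=\sum_jr_j^k\delta_{x_j}$. If
\[
\int_{B_r(x)}\int_0^r\beta_\mu(z,s)^2\frac{ds}s\,d\mu(z)\le Jr^k\qquad\text{for all $x$ and all }r\le2,
\]
then $\mu(B_1)\le C(m)(1+J^{1/2})$.
\end{theorem}

In \cite{NV1} this is stated for small $J$. The general case follows, because multiplying all radii by $t\le1$ multiplies $\mu$ by $t^k$ and $J$ by $t^{2k}$.

\begin{theorem}[Azzam--Tolsa \cite{AT}]\label{thm:AT}
Let $S$ be a Borel set with $\Ha^k(S)<\infty$, and let $\mu$ be the restriction of $\Ha^k$ to $S$. If $\int_0^1\beta_\mu(x,r)^2\frac{dr}r<\infty$ for $\mu$-a.e. $x$, then $S$ is countably $k$-rectifiable.
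\end{theorem}

\begin{theorem}[Stationary Lipschitz graphs]\label{thm:known}
Solutions and the sets $K(g)$ are as in Section \ref{s:end}.
\begin{itemize}
\item[(i)] If $L$-Lipschitz $Q$-valued maps with stationary graphs converge locally uniformly, their graphs converge as varifolds to the graph of the limit, which is therefore stationary.
\item[(ii)] For every solution $g$ we have $\dim K(g)\le m-3$, and $K(g)=\emptyset$ if $m=2$ \textup{(\cite{BK}; see also \cite[Theorem B]{KMW})}.
\item[(iii)] Let $g_0$ be a non-flat $2$-valued model cone. There are $\delta,r,C>0$ such that the following holds for each solution $g$ on $B_2$ with $\sup\G(g,g_0)<\delta$. At every point of $\Delta(g)\cap B_r$ the tangent map is unique and is a non-flat model cone. The corresponding points of $\bG_g$ lie in a $C$-Lipschitz graph over an $(m-1)$-plane \textup{(\cite{BK}; see also \cite{BKMW})}.
\item[(iv)] A solution $g$ has density at least $2$ over $\Delta(g)$. If its domain is connected, $\Delta(g)$ is either the whole domain or has empty interior \textup{(\cite{HS})}.
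\item[(v)] A single-valued Lipschitz map with stationary graph is analytic outside a closed set of dimension at most $m-4$. This set is empty if $m\le3$, if $n=1$, or if the Lipschitz constant is at most $\eps(m,n)$ \textup{(\cite{All,Bar,FC} and the De Giorgi--Nash theorem)}.
\end{itemize}
\end{theorem}

Item (i) is standard. By Allard's compactness theorem, a varifold limit is integral. It is supported on the limit graph and has at least its multiplicity. Equality holds because both measures, weighted by the Jacobian of the projection onto $\pi_0$, project to $Q$ times the Lebesgue measure.

\end{document}
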